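\documentclass[12pt,pre,preprint]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Proof of dispersion relations for the nonlinear response of the Lorenz 63 system up to the fourth harmonic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations by Lucarini indicate that the linear and second harmonic susceptibilities of the Lorenz 63 system obey
Kramers-Kronig relations and sum rules, although the system is not Axiom A. We prove these relations for the deterministic
equations at the classical parameters, and extend them to the third and fourth harmonics. The main step is to show that
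Ruelle's Green functions of order $n\le4$ decay exponentially in all their time lags, for all polynomial perturbation fields
and smooth observables. For the forcing and the observable used in the simulations we obtain, at order $n$, $n$ pairs of
dispersion relations and $2n$ sum rules. The non-vanishing sum rule is found in closed form, and for the second harmonic it
equals $3/4$ of the value given earlier. We also prove that the susceptibilities describe the harmonics of the ensemble
averaged signal at small amplitude $\epsilon$, for times between a multiple of $\log(1/\epsilon)$ and a power of $1/\epsilon$.
The order reached is set by the ratio $4.43\ldots$ of two eigenvalues at the origin.
\end{abstract}
\maketitle
\tableofcontents
\newpage

\section{Introduction}

Response theory aims at predicting the statistics of a weakly forced system from properties of its unforced state. Near
equilibrium, Kubo \cite{Kubo} expressed each order of the response through a causal Green function. In the frequency domain
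causality leads to Kramers-Kronig (K-K) relations between the real and imaginary parts of the susceptibility, and to sum
rules. In optics these constraints are known for harmonic generation of any order \cite{BS,BL}.

Ruelle \cite{Rue98} carried the formalism over to the non equilibrium steady states of Axiom A systems. The linear theory for
uniformly hyperbolic flows was established in \cite{Rue08,BuLi}, and Lucarini \cite{Luc08} derived K-K relations and sum rules
for the harmonic susceptibilities in the Axiom A setting.

The Lorenz 63 system \cite{Lor} lies outside this setting, because its attractor contains an equilibrium. Reick \cite{Reick}
found numerically that it has a linear response to periodic forcing. Lucarini \cite{Luc09} then computed the linear and the
second harmonic susceptibility over a wide spectral range, found agreement with the dispersion relations, and described the
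conclusions as heuristic. Causality cannot by itself turn this evidence into a proof. A Green function is an average of
derivatives that grow exponentially along typical orbits and have heavy tails \cite{EHL}, so that a priori its Fourier
transform exists only far above the real axis. For piecewise expanding maps the susceptibility can indeed be singular
\cite{Bal}, despite exponential mixing.

The published rigorous results on the Lorenz flow include the existence of the attractor \cite{Tuc,MPP}, exponential mixing
\cite{AMV,AM16}, and continuity of the invariant measure in the parameters \cite{BR}. Bahsoun and Galatolo \cite{BG} showed
that a Lorenz-like cusp can produce linear response in interval maps. We know of no published proof that the frequency
dependent susceptibilities of the Lorenz flow exist on the real axis, even at linear order.

In this paper we prove that the Green functions of orders one to four decay exponentially (Theorem~\ref{thm:decay}). This
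yields the K-K relations and the sum rules for the first four harmonics, with exact constants
(Theorem~\ref{thm:KK}). One constant in \cite{Luc09} turns out to need a correction. We then show that these susceptibilities
govern the forced system at small finite amplitude, long after individual forced and unforced orbits have separated
(Theorem~\ref{thm:finite}).

The proof pairs each unforced orbit with a forced one. The combination of such shadowing with mixing goes back, in response
theory, to Dolgopyat \cite{Dol}. The use of a time shift along the orbit is standard in sensitivity analysis \cite{Wang}, and
measuring displacements relative to the flow speed near an equilibrium is an idea of Liao \cite{Liao}. What we add is a
weighted estimate showing that the pairing is holomorphic in the forcing amplitude, on a disc whose inverse radius has
finite moments of every order below $4.43\ldots$, growing only polynomially with time.

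Section~\ref{sec:back} fixes the definitions and lists the results that we quote. Section~\ref{sec:meth} constructs the
pairing and expands the ensemble averages. The three theorems are proved in Section~\ref{sec:res} and discussed in
Section~\ref{sec:concl}. Appendix~\ref{app:eq} deals with convergence to equilibrium, and Appendix~\ref{app:origin} with
passages close to the origin.

\section{Theoretical Background}\label{sec:back}

\subsection{Green functions and susceptibilities}

We write $u=(x,y,z)$ and study
\begin{equation}\label{forced}
\dot u=F(u)+e(t)X(u),\qquad F(u)=\bigl(\sigma(y-x),\;rx-y-xz,\;xy-bz\bigr),
\end{equation}
with $\sigma=10$, $r=28$, $b=8/3$ and a polynomial vector field $X$. The choice made in \cite{Reick,Luc09} is $X=(0,x,0)$.
Let $\varphi_t$ be the unforced flow, $\rho_0$ its SRB measure, and $\langle\cdot\rangle_0$ the average over $\rho_0$. We set
$\Pi(\tau)\Phi=\Phi\circ\varphi_\tau$ and $L=F\cdot\nabla$.

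Given a real smooth observable $\Phi$ and real polynomial fields $X_1,\dots,X_n$, with $\Lambda_j=X_j\cdot\nabla$, Ruelle's
Green function is
\begin{equation}\label{green}
G^{(n)}(\tau)=\bigl\langle\Lambda_n\Pi(\tau_n)\cdots\Lambda_1\Pi(\tau_1)\Phi\bigr\rangle_0 ,\qquad \tau_j\ge0 .
\end{equation}
We put $|\tau|=\tau_1+\dots+\tau_n$. Suppose that the state is distributed according to $\rho_0$ at time $0$ and then evolves
by \eqref{forced}. The term of order $n$ in $e$ of the ensemble average $\langle\Phi\rangle(t)$ is
\begin{equation}\label{volterra}
\langle\Phi\rangle^{(n)}(t)=\int_{|\tau|\le t}G^{(n)}(\tau)\prod_{j=1}^n e(t-\tau_1-\dots-\tau_j)\,\dd\tau ,
\end{equation}
with all $X_j=X$. The susceptibility for the $n$th harmonic, often written $\chi^{(n)}(n\omega;\omega,\dots,\omega)$, is
\begin{equation}\label{chi}
\chi^{(n)}(\omega)=\int_{[0,\infty)^n}G^{(n)}(\tau)\exp\bigl[\ii\omega\bigl(n\tau_1+(n-1)\tau_2+\dots+\tau_n\bigr)\bigr]\dd\tau .
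\end{equation}
Convergence of this integral for real $\omega$ is part of what must be proved.

\subsection{The Lorenz attractor}

The eigenvalues of $DF$ at the origin are $\lambda_u=(\sqrt{1201}-11)/2$, $-b$, and $-\lambda_u-11$. We set
\begin{equation}
\kappa=\lambda_u/b=4.435\ldots
\end{equation}
The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the time, the orbit
or the size of the forcing. We use the following published results.

(P1) The attractor $\cA$ is singular hyperbolic, and the origin is its only equilibrium \cite{Tuc,MPP}. Thus there is a
continuous invariant splitting $E^s\oplus E^{cu}$ over $\cA$. The line $E^s$ is uniformly contracted and is dominated by the
plane $E^{cu}$, which contains $F$ and whose area is uniformly expanded. The SRB measure $\rho_0$ is unique \cite{APPV}. On a
bounded forward invariant neighborhood $U$ of $\cA$, the bundle $E^s$ extends to an invariant, uniformly contracted $C^1$ line
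field, tangent to a $C^{1+\alpha}$ foliation, for some $\alpha>0$ \cite[Secs.~3--5]{AM17}.

(P2) There is a $C^{1+\alpha}$ cross-section $\Sigma$ made of stable leaves $\cW_{\bar u}$, $\bar u\in[-1,1]$
\cite[Sec.~2]{AMV}. The return time $\vartheta(\bar u)$ is constant on leaves and satisfies
$c\le\vartheta(\bar u)\le C+\lambda_u^{-1}\log(1/|\bar u|)$. The return map sends $\cW_{\bar u}$ into $\cW_{\bar f(\bar u)}$,
where $\bar f$ is eventually expanding and $1/\bar f'$ is H\"older on each side of $0$. By Keller's theorem \cite{Kel,BMR},
the images of Lebesgue measure under the iterates $\bar f^j$ have uniformly bounded densities.

(P3) There is an induced map of $\bar f$ on an interval $\bar Y$ whose suspension semiflow $\bar\varphi_t$ has the following
properties \cite[Thm.~2.1 and Sec.~4.1]{AM16}. A point $(\bar u,s)$ of the suspension stands for the leaf
$\varphi_s(\cW_{\bar u})$. The measure $\rho_0$ is obtained by spreading along these leaves an invariant probability $\bar\rho$,
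whose density is H\"older, bounded below, and independent of $s$. Moreover,
\begin{equation}\label{AM}
\Bigl|\int\bar v\;\bar w\circ\bar\varphi_t\,\dd\bar\rho-\int\bar v\,\dd\bar\rho\int\bar w\,\dd\bar\rho\Bigr|
\le Ce^{-ct}\|\bar v\|_{\alpha,2}\|\bar w\|_\infty ,
\end{equation}
where $\|\bar v\|_{\alpha,2}$ is the sum of the $\alpha$-H\"older norms in $\bar u$ of $\bar v$, $\partial_s\bar v$ and
$\partial_s^2\bar v$.

(P4) For continuous $\psi$ and $\delta>0$, the set of $u\in U$ whose time average of $\psi$ over $[0,T]$ differs from
$\langle\psi\rangle_0$ by more than $\delta$ has exponentially small volume as $T\to\infty$ \cite{AST}, \cite[Thm.~J]{CYZ}.

The next statement is proved in \cite{AT} for an open set of singular hyperbolic flows. In Appendix~\ref{app:eq} we derive it
for the classical parameters from (P3) and (P4).

\begin{lemma}\label{lem:eq}
For every $C^3$ probability density $h$ with compact support in $U$, every $\Psi\in C^1(U)$ and every $t\ge0$,
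\[
\Bigl|\int h\;\Psi\circ\varphi_t\,\dd u-\langle\Psi\rangle_0\Bigr|\le Ce^{-ct}\|h\|_{C^3}\|\Psi\|_{C^1}.
\]
\end{lemma}

\section{Methods}\label{sec:meth}

Throughout this section we fix $q\in(4,\kappa)$ and work on a time interval $[0,t]$.

\subsection{Unforced orbits}

Choose a point $u_*$ of the support of $\rho_0$ in the interior of the flow box
$\{\varphi_s(\cW_{\bar u}):\bar u\in\bar Y,\ 0<s<\inf\vartheta\}$, and let $B$ be a small closed ball around $u_*$ in this
box. Since $0\ne F(u_*)\in E^{cu}(u_*)$, the flow box theorem gives an analytic first integral $\cI$ near $u_*$ with
$\ker \dd\cI(u_*)=E^{cu}(u_*)$. For $u\in B$ we write
\[
u(s)=\varphi_s(u),\qquad F_s=F(u(s)),\qquad A(s)=DF(u(s)),\qquad \cP(s)=D\varphi_s(u)\ker\dd\cI(u).
\]
The plane $\cP(s)$ contains $F_s$. By domination, the graph of $E^{cu}$ is an attracting set for the flow of planes. By
shrinking $B$ we can therefore keep $(u(s),\cP(s))$ as close as we wish to this graph for all $s\ge0$.

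For $s\le s'$ let $D(s,s')$ be the propagator of $\dot w=Aw$. Let $S(s,s')$ be its stretching factor on $E^s$, and let
$J(s,s')$ and $m(s,s')$ be its area factor and its smallest stretching factor on $\cP(s)$. The strict inequalities implied by
(P1) at one large fixed time persist near the graph of $E^{cu}$. Iterating them gives
\begin{equation}\label{hyp}
S\le C,\qquad S\le Cm,\qquad J\ge c ,
\end{equation}
and the angle between $\cP(s)$ and $E^s$ is bounded below. Choose, continuously in $s$, unit vectors $\xi(s)\in E^s(u(s))$ and
$\nu(s)\in\cP(s)$, with $\nu(s)\perp F_s$. The stretching of $\nu$ modulo the flow direction is
\begin{equation}\label{Gamma}
\Gamma(s,s')=J(s,s')\,|F_s|/|F_{s'}|\ \ge\ m(s,s').
\end{equation}
Both $S$ and $\Gamma$ are multiplicative over consecutive intervals. Near the origin $\Gamma$ can be small, and we record this
in the weights
\begin{equation}\label{weights}
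W(s)=\max_{s\le s'\le t}\frac1{\Gamma(s,s')},\qquad N(u)=\max_{0\le s\le t}\frac{W(s)}{|F_s|}.
\end{equation}
Clearly $1\le W\le CN$. For $s\le s'$ we also have
\begin{equation}\label{Wineq}
\frac{W(s')}{\Gamma(s,s')}\le W(s),\qquad S(s,s')W(s)\le CW(s').
\end{equation}
The first inequality follows from multiplicativity. For the second, consider $S(s,s')/\Gamma(s,s'')$ and use $S\le C\Gamma$.
If $s''\ge s'$, this ratio is at most $C/\Gamma(s',s'')\le CW(s')$. If $s''<s'$, it is at most $CS(s'',s')\le C$.

The exponent $\kappa$ enters only through the next estimate, which is proved in Appendix~\ref{app:origin}.

\begin{lemma}\label{lem:mom}
If $B$ is small enough, then $\int_BN(u)^q\,\dd u\le C(1+t)$.
\end{lemma}

We also need a stability property of the linearized equation.

\begin{lemma}\label{lem:lin}
Let $\tilde D$ be the propagator over $[0,t]$ of a complex linear equation $\dot w=\tilde A(s)w$. Let $\tilde\ell$ be a
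covector and $\tilde\xi$ a vector. If
\[
\delta=\int_0^t|\tilde A-A|\,\dd s+|\tilde\ell-\dd\cI(u)|+|\tilde\xi-\xi(t)|
\]
is smaller than a constant independent of $u$ and $t$, then
\[
\tilde\ell\,\tilde D^{-1}\tilde\xi=\frac{\dd\cI(u)\xi(0)}{S(0,t)}\,\bigl(1+O(\delta)\bigr)\ne0 .
\]
\end{lemma}

\begin{proof}
By \eqref{hyp} and the angle bound, $\|D(s,s')^{-1}\|\le C/S(s,s')$. Since $S$ is multiplicative, Gronwall's inequality for
the backward Duhamel formula gives $\|\tilde D^{-1}-D(0,t)^{-1}\|\le C\delta/S(0,t)$. It remains to note that
$D(0,t)^{-1}\xi(t)=\xi(0)/S(0,t)$ and $|\dd\cI(u)\xi(0)|\ge c$.
\end{proof}

\subsection{Shadowing by forced orbits}

It is convenient to allow a general forcing,
\begin{equation}\label{gen}
\dot v=F(v)+f(s,v),\qquad \|f\|=\int_0^t|f(s,\cdot)|\,\dd s ,
\end{equation}
where $f(s,\cdot)$ is a polynomial field of bounded degree and $|\cdot|$ is a norm on its coefficients. The solution map is
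denoted by $\varphi^f_t$. Along a forced orbit, a smooth Lyapunov function of $\cA$ \cite{Wil} increases by at most $C\|f\|$.
We take for $U$ a small sublevel set of this function. For small $\delta_1>0$ and real $f$ with $\|f\|\le\delta_1$, orbits
starting in $B$ or on $\cA$ then stay in a compact subset of $U$, and orbits starting near $U$ stay in a fixed bounded set.

Let $\|f\|\le\delta_1$. We say that a solution $v$ of \eqref{gen} \emph{shadows} $u\in B$ if
\begin{equation}\label{shadow}
\max_{0\le s\le t}|v(s)-u(s)|<\frac{\delta_1}{1+t},\qquad \cI(v(0))=\cI(u),\qquad v(t)=u(t)+\beta\,\xi(t)
\end{equation}
for some scalar $\beta$. We take $\delta_1$ small enough for each use of Lemma~\ref{lem:lin} below.

For real $f$, shadowing is a one-to-one relation. Indeed, let $w$ be the difference of two forced orbits shadowing the same
$u$, or of two unforced orbits shadowed by the same $v$. By the mean value formula, $w$ solves a linear equation with
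$\int|\tilde A-A|=O(\delta_1)$, and $\tilde\ell w(0)=0$ for some $\tilde\ell=\dd\cI(u)+O(\delta_1)$. In the first case $w(t)$
is a multiple of $\xi(t)$. In the second case $w(t)=\beta\xi(t)-\beta'\xi'$, where $|\beta'|<\delta_1$ and
$|\xi'-\xi(t)|\le C|w(t)|$, because $E^s$ is $C^1$. In both cases $w(t)$ is a multiple of a vector $\xi(t)+O(\delta_1)$, and
Lemma~\ref{lem:lin} forces $w=0$.

We thus have an injective map $g(u)=v(0)$ on the set of shadowed points in the interior of $B$. By Lemma~\ref{lem:lin}, the
implicit function theorem applies to the two equations in \eqref{shadow}. Hence this set is open and $g$ is $C^1$.

To compute the Jacobian of $g$, let $D_u$ and $D_v$ be the propagators along the two orbits. Write $\xi=\xi(t)$ and
$M=1+\beta D\xi$, where $D\xi$ is the derivative at $u(t)$ of the local unit section of $E^s$. Differentiation of
\eqref{shadow} gives
\[
\begin{pmatrix}\dd\cI(v(0))&0\\ D_v&\xi\end{pmatrix}
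\begin{pmatrix}Dg&0\\ -\dd\beta&1\end{pmatrix}
=\begin{pmatrix}\dd\cI(u)&0\\ MD_u&\xi\end{pmatrix}.
\]
We take determinants and use that $\operatorname{div}F$ is constant:
\begin{equation}\label{jac}
\det Dg=\det M\;\exp\Bigl[-\int_0^t\operatorname{div}f(s,v(s))\,\dd s\Bigr]\;
\frac{\dd\cI(u)\,D_u^{-1}M^{-1}\xi}{\dd\cI(v(0))\,D_v^{-1}\xi}.
\end{equation}
The right side makes sense for complex solutions of \eqref{shadow} as well. By Lemma~\ref{lem:lin} it equals
$1+O(\delta_1)$.

We now show that shadowing orbits exist and depend holomorphically on the amplitude.

\begin{lemma}\label{lem:shadow}
There is $c_0>0$ with the following property. Let $u\in B$, let $f$ be real with $\|f\|=1$, and set
\begin{equation}\label{radius}
\zeta_u=\frac{c_0}{(1+t)^2N(u)} .
\end{equation}
Then $\zeta_u\le\delta_1$, and for complex $|\zeta|<\zeta_u$ there is a solution $v_\zeta$ of $\dot v=F(v)+\zeta f(s,v)$ that
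satisfies \eqref{shadow}. It is holomorphic in $\zeta$, real for real $\zeta$, and equal to $u(\cdot)$ for $\zeta=0$.
\end{lemma}

\begin{proof}
For small complex $\theta$, the map $\varphi_\theta$ is holomorphic near $U$ and preserves $F$. We look for a solution of the
form
\[
v(s)=\varphi_{\theta(s)}\bigl(u(s)+w(s)\bigr),\qquad w=a\,\nu+\beta\,\xi .
\]
Substituting and multiplying by $D\varphi_\theta^{-1}$, we obtain
\begin{align}
&\dot w-Aw+\dot\theta F_s=R,\label{lin}\\
&R=\bigl[F(u+w)-F_s-Aw\bigr]-\dot\theta\,\bigl[F(u+w)-F_s\bigr]+\zeta\,D\varphi_\theta(u+w)^{-1}f(s,v).\label{nonlin}
\end{align}
We impose $a(t)=\theta(t)=0$, which gives the last condition in \eqref{shadow}. Since $\cI\circ\varphi_\theta=\cI$ and
$\dd\cI(u)\nu(0)=0$, the middle condition says that $\beta_0=\beta(0)$ satisfies
\begin{equation}\label{bc}
\beta_0=-\frac{\cI(u+w(0))-\cI(u)-\dd\cI(u)w(0)}{\dd\cI(u)\xi(0)} .
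\end{equation}

First regard $(R,\beta_0)$ as given, and decompose $R=R_FF_s+R_\nu\nu+R_\xi\xi$. The coefficients $R_\nu$, $R_\xi$ and
$R_F|F_s|$ are $O(|R|)$. The component of $A\nu-\dot\nu$ along the flow is $\gamma F_s$, with $|\gamma||F_s|\le2|A|$; this
follows by differentiating the relation $\nu\cdot F_s=0$. The solution of \eqref{lin} is
\begin{align*}
a(s)&=-\int_s^t\frac{R_\nu(s')}{\Gamma(s,s')}\,\dd s',\\
\beta(s)&=S(0,s)\beta_0+\int_0^sS(s',s)R_\xi(s')\,\dd s',\\
\theta(s)&=-\int_s^t(\gamma a+R_F)\,\dd s' .
\end{align*}
On pairs $(R,\beta_0)$ we use the norm $\int_0^t|R|/W\,\dd s+|\beta_0|/W(0)$. If this norm is less than $\varrho$, then
\eqref{weights} and \eqref{Wineq} give
\begin{equation}\label{apriori}
|w(s)|\le C\varrho\,W(s),\qquad \int_0^t|\dot\theta|\,\dd s\le C\int_0^t\frac{|a|+|R|}{|F_s|}\,\dd s\le C(1+t)N\varrho .
\end{equation}
Take $\varrho=c_1/[(1+t)^2N]$. Then $|w|+|\theta|\le Cc_1/(1+t)$, so that for small $c_1$ the first condition in
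\eqref{shadow} holds.

Now insert $(w,\theta)$ in the right sides of \eqref{nonlin} and \eqref{bc}. This defines a new pair $(R,\beta_0)$, which
depends holomorphically on the old pair and on $\zeta$. By \eqref{apriori}, its norm is at most
\[
C\int_0^t\frac{|w|^2+|\dot\theta||w|}{W}\,\dd s+C\,\frac{|w(0)|^2}{W(0)}+C|\zeta|
\le C_1\bigl[(1+t)N\varrho^2+|\zeta|\bigr].
\]
Let $c_1\le1/(8C_1)$ and $c_0=c_1/(8C_1)$. For $|\zeta|<\zeta_u$ the ball of radius $\varrho$ is then mapped into the ball of
radius $\varrho/4$. By Cauchy's estimate, the map has Lipschitz constant at most $1/3$ on the smaller ball. Its iterates
starting from $0$ converge, uniformly in $\zeta$, to a fixed point. They are holomorphic in $\zeta$, real for real $\zeta$, and
zero for $\zeta=0$, and so is the limit. Finally, $N\ge c$ gives $\zeta_u\le\delta_1$ if $c_1$ is small.
\end{proof}

\subsection{Expansion of the ensemble averages}

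Fix a smooth probability density $h$ supported in the interior of $B$, and let
\[
E(f)=\int h\;\Phi\circ\varphi_t^f\,\dd u .
\]
We denote by $E_j(f)$ the $j$th Taylor coefficient of $\zeta\mapsto E(\zeta f)$ at $0$. It is a homogeneous polynomial of
degree $j$ in $f$. Direct differentiation gives only bounds that grow exponentially with $t$. Shadowing gives polynomial ones.

\begin{proposition}\label{prop:exp}
Let $K=(1+t)^{2q+1}$. For real $f$ with $\|f\|\le\delta_1$,
\begin{equation}\label{expansion}
|E_j(f)|\le CK\|f\|^j\quad(0\le j\le4),\qquad \Bigl|E(f)-\sum_{j=0}^4E_j(f)\Bigr|\le CK\|f\|^q .
\end{equation}
\end{proposition}

\begin{proof}
We write the forcing as $\zeta f$, with $\|f\|=1$ and $0<\zeta\le\delta_1$. For $u\in B$, take the Taylor polynomial of degree
four of the function $(v',v'')\mapsto h(v')\Phi(v'')$ at $(u,u(t))$. Evaluate it at $(v_\zeta(0),v_\zeta(t))$ and multiply by
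the right side of \eqref{jac}. The result is a holomorphic function on the disc of radius $\zeta_u$, bounded there by $C$. Its
Taylor coefficients therefore satisfy $|H_j(u)|\le C\zeta_u^{-j}$.

By the Schwarz lemma, $|v_\zeta(s)-u(s)|\le C\zeta/\zeta_u$. Hence on the set
$B_\zeta=\{u\in\operatorname{int}B:\zeta_u\ge2\zeta\}$ we have
\[
h(g(u))\,\Phi\bigl(\varphi_t^{\zeta f}(g(u))\bigr)\det Dg(u)=\sum_{j=0}^4H_j(u)\zeta^j+O\bigl((\zeta/\zeta_u)^5\bigr).
\]
Since $4<q<5$, the remainder is $O((\zeta/\zeta_u)^q)$ on $B_\zeta$. Each of the terms $H_j(u)\zeta^j$ obeys the same bound on
the rest of the interior of $B$. Lemma~\ref{lem:mom} gives $\int_B\zeta_u^{-q}\dd u\le CK$. As $g$ is injective with positive
Jacobian, a change of variables yields
\begin{equation}\label{good}
\int_{g(B_\zeta)}h\;\Phi\circ\varphi_t^{\zeta f}\,\dd u=\sum_{j=0}^4\zeta^j\int_BH_j\,\dd u+O(K\zeta^q).
\end{equation}

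At fixed $t$ the function $N$ is bounded on $B$. For sufficiently small $\zeta$, the set $B_\zeta$ is therefore the whole
interior of $B$, and $g$ is uniformly close to the identity. By Brouwer's theorem, $g(B_\zeta)$ then contains the support of
$h$. Letting $\zeta\to0$ in \eqref{good} identifies $\int_BH_j\,\dd u$ with $E_j(f)$. The first bound in \eqref{expansion}
follows, because $\zeta_u^{-j}\le\zeta_u^{-q}$.

It remains to control the initial conditions outside $g(B_\zeta)$. For the observable $\Phi=1$ we have $E\equiv1$, so
\eqref{good} shows that they have total probability $O(K\zeta^q)$. A general $\Phi$ is bounded along the forced orbits, and so
their contribution to $E(\zeta f)$ is also $O(K\zeta^q)$.
\end{proof}

Because \eqref{expansion} involves the forcing only through $\|f\|$, it extends to impulses. Let $Z_1,Z_2,\dots$ be a fixed
number of polynomial fields, applied in this order at given times, some of which may coincide. At the $i$th time the state
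jumps by the time-one map of $Z_i$. This evolution is the limit of short consecutive pulses with time integrals $Z_i$. At fixed
$t$ the solution maps converge, together with their derivatives in the coefficients of the $Z_i$. Thus, for $t\ge1$,
\eqref{expansion} holds with $\|f\|=\sum_i|Z_i|$. In particular, the Taylor polynomial of degree four of $E$ in these
coefficients has all its own coefficients $O(K)$.

\section{Results}\label{sec:res}

\subsection{Decay of the Green functions}

\begin{theorem}\label{thm:decay}
There is $c>0$ such that, for $n\le4$, all polynomial fields $X_1,\dots,X_n$ and every smooth observable $\Phi$, the Green
function \eqref{green} and each of its partial derivatives are $O(e^{-c|\tau|})$ on $[0,\infty)^n$.
\end{theorem}

\begin{proof}
The function averaged in \eqref{green} has $C^1$ norm at most $Ce^{C|\tau|}$ on $U$. Let $T$ be a large multiple of
$1+|\tau|$. By Lemma~\ref{lem:eq},
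\[
G_T=\int h\;\Pi(T)\Lambda_n\Pi(\tau_n)\cdots\Lambda_1\Pi(\tau_1)\Phi\,\dd u=G^{(n)}(\tau)+O(e^{-|\tau|}).
\]
We use Proposition~\ref{prop:exp} with $t=T+|\tau|$, so that $K$ is polynomial in $|\tau|$.

Apply the impulse $\epsilon_iX_i$ at time $t-\tau_1-\dots-\tau_i$, in the order $i=n,\dots,1$. Then
$G_T=\partial_{\epsilon_1}\cdots\partial_{\epsilon_n}E$ at zero. For $I\subset\{1,\dots,n\}$ and small $\epsilon>0$, let $E^I$
be the value of $E$ when $\epsilon_i=\epsilon$ for $i\in I$ and $\epsilon_i=0$ otherwise. The mixed difference removes all
monomials that do not contain every $\epsilon_i$, so \eqref{expansion} gives
\begin{equation}\label{diff}
\Delta=\sum_I(-1)^{n-|I|}E^I=\epsilon^nG_T+O\bigl(K\epsilon^{\min(n+1,q)}\bigr).
\end{equation}

We now bound $\Delta$ by mixing. Let $\tau_j$ be the largest lag, so that $\tau_j\ge|\tau|/4$. We insert two more impulses,
both translations of length at most $\eta=\epsilon^q$. One comes immediately after impulse $j$. The other comes immediately
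before impulse $j-1$, or before the observation if $j=1$. By \eqref{expansion}, this changes each $E^I$ by $O(K\epsilon^q)$.
Averaging the two translations independently against a smooth mollifier of radius $\eta$, we obtain
\[
E^I=\int h_I\;\Psi_I\circ\varphi_{\tau_j}\,\dd u+O(K\epsilon^q).
\]
Here $h_I$ is the mollified distribution of the state after impulse $j$. It is supported in $U$ and has
$\|h_I\|_{C^3}\le C\eta^{-6}$. The function $\Psi_I$ is the mollification of $\Phi$ composed with the evolution that follows the
lag $\tau_j$. That composition is bounded, so $\|\Psi_I\|_{C^1}\le C\eta^{-1}$. Lemma~\ref{lem:eq} gives
\[
E^I=\langle\Psi_I\rangle_0+O\bigl(K\epsilon^q+\epsilon^{-7q}e^{-c\tau_j}\bigr).
\]
The function $\Psi_I$ depends only on $I\cap\{1,\dots,j-1\}$, so the main terms cancel in $\Delta$. Comparing with
\eqref{diff}, we find
\[
|G_T|\le C\bigl(K\epsilon^{q-4}+\epsilon^{-7q-4}e^{-c|\tau|/4}\bigr).
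\]
Take $\epsilon$ to be a small multiple of $e^{-c'|\tau|}$, with $c'=c/[8(7q+4)]$. Both terms are then exponentially small, at a
rate that does not depend on the fields or on the observable.

A derivative in $\tau_j$ inserts $L$ next to $\Pi(\tau_j)$. We move $L$ to the right, using that it commutes with $\Pi$ and that
$[L,\Lambda_i]=[F,X_i]\cdot\nabla$. The result is a finite sum of Green functions of order $n$, in which either one field is
replaced by the polynomial field $[F,X_i]$, or $\Phi$ is replaced by $L\Phi$. The bound on all derivatives follows by induction.
\end{proof}

Consequently, \eqref{chi} converges and is holomorphic in a half plane $\operatorname{Im}\omega>-c$, for every polynomial $X$,
smooth $\Phi$ and $n\le4$. The susceptibilities with unequal input frequencies, such as the Kerr term, also exist at all real
frequencies up to this order.

\subsection{Asymptotic behavior, Kramers-Kronig relations, and sum rules}

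We now specialize to the experiment of \cite{Reick,Luc09}.

\begin{theorem}\label{thm:KK}
Let $X=(0,x,0)$, $\Phi=z$ and $1\le n\le4$. Then $\chi^{(n)}$ is holomorphic in a half plane $\operatorname{Im}\omega>-c$. As
$|\omega|\to\infty$ with $\operatorname{Im}\omega\ge0$,
\begin{equation}\label{asym}
\chi^{(n)}(\omega)=\frac{\alpha_n}{\omega^{2n}}+O\bigl(|\omega|^{-2n-1}\bigr),\qquad
\alpha_n=(-1)^n\frac{(2n)!}{2\,(n!)^4}\,\sigma^{n-1}\langle x^2\rangle_0 .
\end{equation}
For $\omega>0$ and $p=0,\dots,n-1$, with $\mathrm P$ denoting the principal value,
\begin{align}
-\frac\pi2\,\omega^{2p-1}\operatorname{Im}\chi^{(n)}(\omega)&=\mathrm P\!\int_0^\infty
\frac{\omega'^{2p}\operatorname{Re}\chi^{(n)}(\omega')}{\omega'^2-\omega^2}\,\dd\omega',\label{KK1}\\
\frac\pi2\,\omega^{2p}\operatorname{Re}\chi^{(n)}(\omega)&=\mathrm P\!\int_0^\infty
\frac{\omega'^{2p+1}\operatorname{Im}\chi^{(n)}(\omega')}{\omega'^2-\omega^2}\,\dd\omega'.\label{KK2}
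\end{align}
The following sum rules hold, with absolutely convergent integrals:
\begin{align}
\int_0^\infty\omega^{2p}\operatorname{Re}\chi^{(n)}(\omega)\,\dd\omega&=0,\qquad 0\le p\le n-1,\label{SR1}\\
\int_0^\infty\omega^{2p+1}\operatorname{Im}\chi^{(n)}(\omega)\,\dd\omega&=0,\qquad 0\le p\le n-2,\label{SR2}\\
S_n:=\int_0^\infty\omega^{2n-1}\operatorname{Im}\chi^{(n)}(\omega)\,\dd\omega&=-\frac\pi2\,\alpha_n .\label{SR3}
\end{align}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:decay} allows us to integrate \eqref{chi} by parts $2n+1$ times in each variable. With $\Lambda=x\partial_y$,
this gives, for $\operatorname{Im}\omega\ge0$,
\begin{equation}\label{parts}
\chi^{(n)}(\omega)=\sum_{k_1+\dots+k_n\le n}
\frac{\langle\Lambda L^{k_n}\cdots\Lambda L^{k_1}z\rangle_0}{\prod_{j=1}^n\bigl[-\ii(n-j+1)\omega\bigr]^{k_j+1}}
+O\bigl(|\omega|^{-2n-1}\bigr).
\end{equation}
Grade polynomials by their degree in $y$. The operator $\Lambda$ lowers the degree by one. The only part of $L$ that raises it
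is $L_+=\sigma y\partial_x+xy\partial_z$, which raises it by one. Hence the terms with $\sum k_j<n$ vanish, and in those with
$\sum k_j=n$ we may replace $L$ by $L_+$. Both $L_+$ and $\Lambda$ annihilate $z-x^2/(2\sigma)$, so we may also replace $z$ by
$x^2/(2\sigma)$.

On quadratic forms $Q(x,y)$ the operator $L_+$ is nilpotent. Define $\cT_0(Q)=Q|_{y=0}$ and
\[
\cT_n(Q)=\Lambda(1-L_+)^{-1}\Lambda(2-L_+)^{-1}\cdots\Lambda(n-L_+)^{-1}Q\,\big|_{y=0}.
\]
Expand each inverse in powers of $L_+$. For $Q=x^2$, setting $y=0$ selects exactly the terms with $\sum k_j=n$. The sum in
\eqref{parts} is therefore $(-\ii\omega)^{-2n}\langle\cT_n(x^2)\rangle_0/(2\sigma)$.

Applying the identity $\cT_n((n-L_+)Q)=\cT_{n-1}(\Lambda Q)$ to $Q=x^2$, $xy$ and $y^2$, we obtain
\begin{gather*}
n\cT_n(x^2)=2\sigma\cT_n(xy),\qquad n\cT_n(xy)=\sigma\cT_n(y^2)+\cT_{n-1}(x^2),\\
n\cT_n(y^2)=2\cT_{n-1}(xy).
\end{gather*}
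The first relation also holds for $n=0$. Eliminating $\cT(xy)$ and $\cT(y^2)$ gives
\[
\cT_n(x^2)=\frac{2\sigma(2n-1)}{n^3}\,\cT_{n-1}(x^2),\qquad\text{hence}\qquad
\cT_n(x^2)=\frac{(2n)!}{(n!)^4}\,\sigma^nx^2 .
\]
This proves \eqref{asym}.

For $p\le n-1$ the function $\omega^{2p}\chi^{(n)}(\omega)$ is holomorphic near the closed upper half plane and is
$O(|\omega|^{-2})$ there. Since $G^{(n)}$ is real, $\chi^{(n)}(-\omega)$ is the complex conjugate of $\chi^{(n)}(\omega)$ for
real $\omega$. Cauchy's formula then gives \eqref{KK1} and \eqref{KK2}.

Finally, integrate $\omega^k\chi^{(n)}(\omega)$ around a large upper half disc. The arc contributes $0$ in the limit if
$k\le2n-2$, and $\ii\pi\alpha_n$ if $k=2n-1$. Together with the symmetry just noted, this gives \eqref{SR1}--\eqref{SR3}. The
last integral converges absolutely because $\alpha_n$ is real, so that
$\operatorname{Im}\chi^{(n)}(\omega)=O(\omega^{-2n-1})$ on the real axis.
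\end{proof}

Explicitly, the non-vanishing sum rules are
\begin{equation}
\begin{aligned}
S_1&=\frac\pi2\langle x^2\rangle_0,&\qquad S_2&=-\frac{3\pi}8\,\sigma\langle x^2\rangle_0,\\
S_3&=\frac{5\pi}{36}\,\sigma^2\langle x^2\rangle_0,&\qquad S_4&=-\frac{35\pi}{1152}\,\sigma^3\langle x^2\rangle_0 .
\end{aligned}
\end{equation}
The value of $S_1$ agrees with \cite{Luc09}. For the second harmonic, the arXiv version of that paper gives
$\alpha_2=\sigma\langle x^2\rangle_0$ and $S_2=-(\pi/2)\sigma\langle x^2\rangle_0$, with the same normalization as ours. Both
values must be multiplied by $3/4$.

The correction is easily checked by hand. Only two terms of \eqref{parts} contribute for $n=2$, namely
$\Lambda L\Lambda Lz=2\sigma x^2$ and $\Lambda^2L^2z=2\sigma x^2$. Their denominators are $4\omega^4$ and $8\omega^4$, so that
$\alpha_2=(\frac12+\frac14)\sigma\langle x^2\rangle_0$. The simulations in \cite{Luc09} were reported to agree with the
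uncorrected value. We have not repeated them and cannot say how the difference arises.

The proposal of \cite{Luc09} to recover the Prandtl number from the spectra now reads $\sigma=-4S_2/(3S_1)$. The third harmonic
adds a test with no free constant, $S_1S_3/S_2^2=40/81$.

\subsection{Response at finite amplitude}

It remains to relate the susceptibilities to the signal of the forced system. As in \cite{Luc09}, the initial conditions are
drawn from $\rho_0$.

\begin{theorem}\label{thm:finite}
Let $X$ be polynomial, $\Phi$ smooth and $4<q<\kappa$. Suppose that $e$ is real and measurable, $|e|\le2\epsilon$, and
$(1+t)\epsilon$ is sufficiently small. Then
\begin{equation}\label{volt4}
\Bigl|\langle\Phi\rangle(t)-\langle\Phi\rangle_0-\sum_{n=1}^4\langle\Phi\rangle^{(n)}(t)\Bigr|\le C(1+t)^{15}\epsilon^q .
\end{equation}
If $e(t)=2\epsilon\cos\omega t$ with fixed $\omega>0$, then for $1\le n\le4$
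\begin{equation}\label{estimator}
\frac{\omega}{2\pi\epsilon^n}\int_t^{t+2\pi/\omega}\langle\Phi\rangle(s)\,e^{\ii n\omega s}\,\dd s
=\chi^{(n)}(\omega)+O\bigl(\epsilon^2+(1+t)^{15}\epsilon^{q-n}+\epsilon^{1-n}e^{-ct}\bigr).
\end{equation}
In particular, there is $C_0$ such that the left side of \eqref{estimator} tends to $\chi^{(n)}(\omega)$ as $\epsilon\to0$,
uniformly for $C_0\log(1/\epsilon)\le t\le\epsilon^{-1/40}$.
\end{theorem}

\begin{proof}
Let $f=e(s)X$, so that $\|f\|\le Ct\epsilon$. The function $\Phi\circ\varphi_t^f$ and its Taylor coefficients of order at most
four in the amplitude have $C^1$ norms at most $Ce^{Ct}$ on $U$. Their averages over $\rho_0$ are $\langle\Phi\rangle(t)$,
$\langle\Phi\rangle_0$ and the terms \eqref{volterra}.

Let $T$ be a large multiple of $1+t+\log(1/\epsilon)$. By Lemma~\ref{lem:eq}, these averages change by $O(\epsilon^5)$ if we
start instead from the density $h$ at time $-T$, with no forcing before time $0$. We then apply Proposition~\ref{prop:exp} on
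$[-T,t]$, with an exponent $q'\in(q,\kappa)$. The left side of \eqref{volt4} is at most
\[
C(1+t+T)^{2q'+1}(t\epsilon)^{q'}+C\epsilon^5 .
\]
Since $3\kappa+1<15$ and $\epsilon^{q'-q}$ absorbs the logarithms, \eqref{volt4} follows.

For monochromatic forcing, Theorem~\ref{thm:decay} lets us remove the restriction $|\tau|\le t$ in \eqref{volterra}, with an
error $O(\epsilon e^{-ct})$. The term of order $j$ then becomes a trigonometric polynomial in $\omega t$ of size
$O(\epsilon^j)$. It contains $e^{-\ii n\omega t}$ only if $j-n$ is even and nonnegative, and for $j=n$ the coefficient is
$\epsilon^n\chi^{(n)}(\omega)$. This proves \eqref{estimator}. For the last statement take $q=4.4$ and $C_0=4/c$, and note that
$15/40<0.4$.
\end{proof}

\section{Conclusions}\label{sec:concl}

The dispersion relations that were observed numerically in \cite{Luc09} hold exactly for the susceptibilities \eqref{chi} of the
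deterministic Lorenz 63 system, and they extend to the third and fourth harmonics. They follow from the exponential decay of the
Green functions, which we have proved for arbitrary polynomial forcing fields and smooth observables. The high frequency
coefficients and the non-vanishing sum rules are given by the single formula \eqref{asym}, which corrects the second harmonic
value by a factor $3/4$.

The proof also shows how the equilibrium affects the response. An orbit that spends a time $\tau$ near the origin has its
sensitivity amplified by at most about $e^{b\tau}$, and such a passage has probability at most of order $e^{-\lambda_u\tau}$.
Averages of order $n$ are thus under control as long as $nb<\lambda_u$.

Two questions are not settled here. First, the computation of $\alpha_n$ is valid for every $n$, but we prove neither decay nor
growth of the Green functions for $n\ge5$. Second, the operational definition in \cite{Reick,Luc09} lets the time tend to
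infinity before the amplitude tends to zero. Theorem~\ref{thm:finite} treats a joint limit, in which the time may be as large
as a power of $1/\epsilon$, and it does not cover infinite time at fixed $\epsilon$. We also recall that (P1)--(P4) rest on
Tucker's computer assisted theorem. No other numerical input is used.

\appendix

\section{Convergence to equilibrium}\label{app:eq}

We prove Lemma~\ref{lem:eq} for a density $h$ of arbitrary total mass, with $\langle\Psi\rangle_0$ multiplied by $\int h$.

Suppose first that $h$ is supported in $B$. The leaf label $\bar u$, the position along the leaf and the flow time $s$ form
$C^{1+\alpha}$ coordinates on $B$. In these coordinates the volume has a H\"older density, which depends on $s$ only through
the factor $e^{s\operatorname{div}F}$. Integrating $h$ along the leaves gives a measure $\bar v\,\dd\bar\rho$ on the suspension
of (P3), with $\|\bar v\|_{\alpha,2}\le C\|h\|_{C^3}$.

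Let $\bar w(\bar u,s)$ be the value of $\Psi\circ\varphi_{s+t/2}$ at the midpoint of $\cW_{\bar u}$. If
$u\in\varphi_s(\cW_{\bar u})$ and $\bar\varphi_{t/2}(\bar u,s)=(\bar u',s')$, then $\varphi_t(u)$ lies on
$\varphi_{s'+t/2}(\cW_{\bar u'})$. This curve has length $O(e^{-ct})$, so
\[
\Psi(\varphi_t(u))=\bar w\bigl(\bar\varphi_{t/2}(\bar u,s)\bigr)+O\bigl(e^{-ct}\|\Psi\|_{C^1}\bigr).
\]
For the same reason, $\langle\Psi\rangle_0=\langle\Psi\circ\varphi_{t/2}\rangle_0$ differs from $\int\bar w\,\dd\bar\rho$ by
$O(e^{-ct}\|\Psi\|_{C^1})$. The claim in this case follows from \eqref{AM}.

For general $h$, choose a smooth $\psi\ge0$ supported in $B$ with $\langle\psi\rangle_0>0$. Define
\[
\mathcal Q_s=\exp\Bigl[-\int_0^s\psi\circ\varphi_{s'}\,\dd s'\Bigr],\qquad\text{so that}\qquad
h=h\mathcal Q_T+\int_0^Th\,\mathcal Q_s\,\psi\circ\varphi_s\,\dd s .
\]
By (P4) with $\delta=\langle\psi\rangle_0/2$, we have $\int|h|\mathcal Q_T\,\dd u\le Ce^{-cT}\|h\|_\infty$. The image under
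$\varphi_s$ of the density $h\,\mathcal Q_s\,\psi\circ\varphi_s$ is supported in $B$ and has $C^3$ norm at most
$Ce^{Cs}\|h\|_{C^3}$. We apply the first case to it, with time $t-s$, and integrate over $s$. The total error is at most
\[
C\bigl(e^{-cT}+Te^{CT-c(t-T)}\bigr)\|h\|_{C^3}\|\Psi\|_{C^1}.
\]
Taking $T$ to be a small multiple of $t$ completes the proof.

\section{Passages close to the origin}\label{app:origin}

We prove Lemma~\ref{lem:mom}. Choose $\delta>0$ with $q(b+\delta)<\lambda_u$. The plane $E^{cu}(0)$ is spanned by the $z$ axis
and by the unstable eigenvector, which lies in the $(x,y)$ plane. These directions are orthogonal, so
$w\cdot DF(0)w\ge-b|w|^2$ on $E^{cu}(0)$. Let $V$ be a small ball around the origin, disjoint from $\Sigma$ and $B$. If $V$ and
$B$ are small enough, then $w\cdot A(s)w\ge-(b+\delta)|w|^2$ whenever $u(s)\in V$ and $w\in\cP(s)$. During a visit to $V$ we
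therefore have
\begin{equation}\label{mV}
m(s,s')\ge e^{-(b+\delta)(s'-s)} .
\end{equation}

Let $T_V(u)$ be the duration of the longest visit to $V$ within $[0,t]$. We claim that
\begin{equation}\label{NV}
N(u)\le Ce^{(b+\delta)T_V(u)} .
\end{equation}
We have to bound $1/(\Gamma(s,s')|F_s|)$ for $s\le s'\le t$. If $u(s)\notin V$, then $|F_s|\ge c$, and \eqref{hyp} and
\eqref{Gamma} give $\Gamma(s,s')\ge c$. The quantity is then bounded.

Otherwise $s$ belongs to a visit $[s_0,s_1]$. If $s'>s_1$, then $\Gamma(s_1,s')\ge c$ by the previous case, so we may assume
$s'\le s_1$. The vector $F_s\in\cP(s)$ solves the linearized equation, and $|F_{s_0}|\ge c$. By \eqref{Gamma} and \eqref{mV},
\[
\frac1{\Gamma(s,s')|F_s|}\le\frac{C}{m(s,s')\,m(s_0,s)}\le Ce^{(b+\delta)(s'-s_0)} ,
\]
which proves \eqref{NV}.

Each visit to $V$ lies between two successive crossings of $\Sigma$, and at most $C(1+t)$ crossings occur before time $t$. Let
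$\bar u$ be the leaf label of $u$. By (P2), $T_V(u)>\tau$ implies $|\bar f^j(\bar u)|\le Ce^{-\lambda_u\tau}$ for some
$j\le C(1+t)$. The images of Lebesgue measure under the $\bar f^j$ have uniformly bounded densities, so
\[
\operatorname{vol}\{u\in B:T_V(u)>\tau\}\le C(1+t)\,e^{-\lambda_u\tau}.
\]
Together with \eqref{NV} and $q(b+\delta)<\lambda_u$, this gives $\int_BN^q\,\dd u\le C(1+t)$.

\end{document}
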